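\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\econv}{\mathsf{e}_{\mathrm{conv}}}
\newcommand{\enet}{\mathsf{e}_{\mathrm{net}}}

\begin{document}

\title{Lipschitz extensions, convex constraints and random partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a metric space. We prove that Lipschitz maps from subsets of $M$ into arbitrary Banach spaces extend to $M$, with a uniformly bounded loss, if and only if $M$ admits separating random partitions at all scales. This is the converse of a theorem of Lee and Naor. The separation modulus is at most a universal multiple of the square of the extension modulus, and the exponent two is optimal.

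It follows that, in such a space, the extensions can be kept in any closed convex set containing the given values. It also follows that the extension modulus of every $n$-dimensional normed space is at least $n^{1/4}/17$.

We also answer a question of Mendel and Naor, by constructing $n$-dimensional subspaces of $\ell_1$ whose metric Markov cotype $2$ constant has the largest possible order, $\sqrt{\log n}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space with at least two points. For $A\subset M$, let $\ee(M,A)$ be the infimum of those $L\geq 1$ for which every $1$-Lipschitz map from $A$ into any Banach space has an $L$-Lipschitz extension to $M$. The \emph{extension modulus} $\ee(M)$ is the supremum of $\ee(M,A)$ over all $A\subset M$.

For finite $M$, the \emph{separation modulus} $\mathrm{SEP}(M)$ is the least $\sigma$ with the following property. For every $\Delta>0$ there is a random partition of $M$, into sets of diameter at most $\Delta$, that separates any two points $x,y$ with probability at most $\sigma d(x,y)/\Delta$. The following theorem is due to Lee and Naor, see \cite{LN} and \cite{Naor}. It also holds for infinite spaces, under measurability assumptions on the partitions.

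\begin{theorem}\label{thm:LN}
There is a universal constant $C$ such that $\ee(M)\leq C\,\mathrm{SEP}(M)$ for every finite metric space $M$.
\end{theorem}

The problem that we address is to characterise the metric spaces with $\ee(M)<\infty$, and in particular to decide whether random partitions are necessary. We show that they are.

Balls $B(x,r)$ are closed. An \emph{$r$-net} is a maximal set of points at mutual distances at least $r$. The unit vectors of $\ell_1(M)$ are denoted by $\delta_a$.

\begin{theorem}\label{thm:main}
For a metric space $M$ the following conditions are equivalent:
\begin{enumerate}[label=\roman*)]
\item\label{i:part} there is $\sigma$ such that for every $\Delta>0$ there are random variables $c(x)$, $x\in M$, on one probability space, with $c(x)$ taking countably many values in $B(x,\Delta)$, and with
\begin{equation*}
\mathbb{P}\big(c(x)\neq c(y)\big)\leq \sigma\frac{d(x,y)}{\Delta}\text{ for all }x,y\in M,
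\end{equation*}
\item\label{i:bar} there is $\Lambda$ such that for every $\Delta>0$ there are probability vectors $\mu_x\in\ell_1(M)$, $x\in M$, with $\mu_x$ supported in $B(x,\Delta)$, and with
\begin{equation}\label{eqn:bar}
\norm{\mu_x-\mu_y}_1\leq \Lambda\frac{d(x,y)}{\Delta}\text{ for all }x,y\in M,
\end{equation}
\item\label{i:K} there is $L$ such that for every closed convex set $K$ in a Banach space, and every $A\subset M$, each $1$-Lipschitz map $u\colon A\to K$ has an $L$-Lipschitz extension $\tilde u\colon M\to K$,
\item\label{i:all} $\ee(M)<\infty$,
\item\label{i:net} the supremum $\enet(M)$ of $\ee(M,A)$ over all $r$-nets $A$, $r>0$, is finite.
\end{enumerate}
Moreover, let $\sigma(M)$, $\beta(M)$, $\econv(M)$ be the infima of the constants in \ref{i:part}, \ref{i:bar}, \ref{i:K} respectively. Then $\sigma(M)\leq\beta(M)\leq 2\sigma(M)$ and
\begin{equation}\label{eqn:main}
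\sqrt{\beta(M)/72}\leq\enet(M)\leq\ee(M)\leq\econv(M)\leq 120\,\beta(M).
\end{equation}
\end{theorem}

The level sets of $c$ in \ref{i:part} form a random partition into sets of diameter at most $2\Delta$. Conversely, one may choose a point in each cell of a partition. Hence $\sigma(M)\leq\mathrm{SEP}(M)\leq2\sigma(M)$ for finite $M$, and
\begin{equation*}
\mathrm{SEP}(M)\leq 144\,\ee(M)^2.
\end{equation*}
Example \ref{exa:cube} shows that the exponent two cannot be lowered. The order of the bound in Theorem \ref{thm:LN} is attained as well, by finite subsets of $\ell_\infty^n$, see \cite{Naor}. The new implication in Theorem \ref{thm:main} is the one from \ref{i:net} to \ref{i:bar}.

The next corollary does not mention partitions. We know of no earlier proof of either of its parts.

\begin{corollary}\label{cor:perm}
There is a universal constant $C$ such that for all metric spaces $M,M'$
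\begin{equation*}
\econv(M)\leq C\,\ee(M)^2\text{ and }\ee(M\times M')\leq C\big(\ee(M)^2+\ee(M')^2\big),
\end{equation*}
where the product carries the maximum metric.
\end{corollary}

\subsection{Barycentres and convex constraints}

Let $v$ be a map between Hilbert spaces. Ciosmak \cite{Ciosmak} asked when every $1$-Lipschitz $u$ with $u-v\in K$ has a $1$-Lipschitz extension obeying the same constraint. He showed that this holds for all closed convex $K$ if $v$ satisfies the barycentric inequalities
\begin{equation}\label{eqn:ciosmak}
\Big\lVert v(x)-\sum_i t_iv(x_i)\Big\rVert\leq\Big\lVert x-\sum_i t_ix_i\Big\rVert.
\end{equation}
Minty's minimax theorem \cite{Minty} turns these inequalities into a choice of a barycentre, and barycentres respect every convex constraint. For convex domains, and for targets of dimension at most three, he also proved the converse. There the extension property is tested on the vertices of one well-chosen simplex, and the constraint forces (\ref{eqn:ciosmak}).

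Theorem \ref{thm:main} has a similar form, for arbitrary metric spaces. Minty's theorem is not available there, and the vectors $\mu_x$ of \ref{i:bar} provide the barycentres instead. For the converse we map a net onto the vertices of a simplex. We choose the norm so that it also records the barycentre of a reference map $v$. Any extension then satisfies the analogue (\ref{eqn:key}) of (\ref{eqn:ciosmak}), and this inequality yields \ref{i:bar}.

Conversely, \ref{i:K} applied to $u-v$ gives the conclusion of \cite{Ciosmak} up to a constant. If $u\colon A\to Y$ and $v\colon M\to Y$ are $1$-Lipschitz and $u-v\in K$ on $A$, then $u$ has a $(2L+1)$-Lipschitz extension with $\tilde u-v\in K$ on $M$.

\subsection{Extension moduli and related literature}

Extension into arbitrary Banach spaces goes back to Johnson, Lindenstrauss and Schechtman \cite{JLS}. Sufficient conditions for $\ee(M)<\infty$ were given by Lee and Naor \cite{LN}, by Lang and Schlichenmaier \cite{LS}, and by Brudnyi and Brudnyi \cite{BB}. For a fixed subset, extendability can be restated in terms of Lipschitz maps into a space of measures, see \cite{AP}. The monograph \cite{Naor} is a detailed account of the moduli $\ee$, $\econv$ and $\mathrm{SEP}$.

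The work closest to our converse is that of Naor and Rabani \cite{NR}, who bounded $\ee$ from below on expander graphs. Their target norm combines an $\ell_1$ norm with a Wasserstein norm, and ours is modelled on it. A related target, derived from a construction of Kalton, is used in \cite{MN}. To our knowledge, no lower bound on $\ee(M)$ in terms of $\mathrm{SEP}(M)$ was known for general metric spaces.

\subsection{Linear extension operators}

Brudnyi and Brudnyi \cite{BB} studied the spaces for which the following quantity is finite. Let $\lambda(M)$ be the infimum of those $L$ such that for every $A\subset M$ some linear operator extends the real Lipschitz functions from $A$ to $M$, multiplying Lipschitz constants by at most $L$. We characterise these spaces by inequalities on finite weighted configurations.

Let $S$ be a finite metric space. Let $h(S)$ be the infimum of those $\Lambda$ with the following property. For every $\Delta>0$, every probability vector $t$ on $S$, and all weights $w_{xy}\geq0$ on unordered pairs, there is a set $T$ contained in a ball of $S$ of radius $\Delta$, with $t(T)>0$, such that
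\begin{equation}\label{eqn:iso}
\sum_{x\in T,\,y\notin T}w_{xy}\leq\frac{\Lambda}{\Delta}\,t(T)\sum_{\{x,y\}}w_{xy}d(x,y).
\end{equation}

\begin{theorem}\label{thm:linear}
Let $h^*(M)$ be the supremum of $h(S)$ over finite sets $S\subset M$ with at least two points. Then
\begin{equation*}
\sqrt{h^*(M)/72}\leq\lambda(M)\leq240\,h^*(M).
\end{equation*}
\end{theorem}

Thus the only obstruction to linear extension is the presence of weighted graphs in which all sets of small diameter expand.

\subsection{Normed spaces}

Naor \cite{Naor} proved that $\ee(X)$ grows at least like a power of $\dim X$ for every normed space $X$; his proof gives the exponent $1/12$. The exponent $1/4$ was known for Euclidean spaces \cite{MN}. We obtain it for all norms.

\begin{theorem}\label{thm:normed}
Let $X$ be an $n$-dimensional real normed space and let $A$ be any net in $X$. Then
\begin{equation*}
\tfrac19\sqrt{\beta(X)}\leq\ee(X,A)\leq14\sqrt{\beta(X)}.
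\end{equation*}
Moreover, $\ee(X)\geq n^{1/4}/17$, and $\ee(\ell_p^n)\geq n^{1/(2p)}/17$ for $1\leq p\leq2$.
\end{theorem}

For $\ell_p^n$ this improves the lower bounds recorded in \cite{Naor} whenever $p\in(1,2)\cup(2,4)$.

\subsection{Subspaces of $\ell_1$}

A Banach space $Y$ has \emph{metric Markov cotype $2$} with constant $N$, see \cite{Ball,MN}, if the following holds. For every stationary reversible Markov chain $(W_s)_{s\geq0}$ on a finite set $S$, every integer $t\geq1$ and every $u\colon S\to Y$, there is $\tilde u\colon S\to Y$ with
\begin{multline}\label{eqn:cotype}
\mathbb{E}\norm{\tilde u(W_0)-u(W_0)}^2+t\,\mathbb{E}\norm{\tilde u(W_1)-\tilde u(W_0)}^2\\
\leq\frac{N^2}{t}\sum_{s=1}^t\mathbb{E}\norm{u(W_s)-u(W_0)}^2.
\end{multline}
The infimum of such $N$ is denoted by $N_2(Y)$.

It was recently shown that Lipschitz maps from subsets of a Hilbert space into $L_1$ extend \cite{NaorH}, and that $N_2(\ell_1)<\infty$ \cite{OAI}. For a subspace $Y\subset\ell_1$, the requirement that $\tilde u$ stay in $Y$ is a convex constraint, and it has a price. Mendel and Naor \cite{MN} showed that $N_2(Y)\leq C\sqrt{\log n}$ if $\dim Y=n$, and found examples with $N_2(Y)\geq c(\log n)^{1/4}$. They asked in \cite[Question 1.16]{MN} whether the upper bound is attained. It is.

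\begin{theorem}\label{thm:cotype}
For every $n\geq16$ there is an $n$-dimensional subspace $Y$ of $\ell_1$ with $N_2(Y)\geq\frac1{13}\sqrt{\log_2n}$.
\end{theorem}

\subsection*{Structure of the paper}
Section \ref{s:tools} compares $\sigma$, $\beta$ and $h$. Section \ref{s:existence} constructs the extensions. Section \ref{s:necess} proves the converse, shows its sharpness, and derives Corollary \ref{cor:perm} and Theorem \ref{thm:linear}. Theorems \ref{thm:normed} and \ref{thm:cotype} are proved in Sections \ref{s:normed} and \ref{s:cotype}. Section \ref{s:further} discusses other targets and the questions that remain.

\section{Barycentric coordinates and the minimax theorem}\label{s:tools}

We call a family $(\mu_x)$ as in \ref{i:bar} a system of \emph{barycentric coordinates} at scale $\Delta$. Note that $\beta(M)\geq1$, since $\mu_x$ and $\mu_y$ have disjoint supports when $\Delta<d(x,y)/2$. We shall twice use the inequality
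\begin{equation}\label{eqn:normalise}
\Big\lVert\frac{\omega}{\norm{\omega}_1}-\frac{\omega'}{\norm{\omega'}_1}\Big\rVert_1\leq\frac{2\norm{\omega-\omega'}_1}{\norm{\omega}_1},
\end{equation}
valid for non-zero vectors $\omega,\omega'$.

The first lemma is the correlated sampling of Kleinberg and Tardos \cite{KT}, in its version with exponential clocks.

\begin{lemma}\label{lem:round}
For every metric space $\sigma(M)\leq\beta(M)\leq2\sigma(M)$.
\end{lemma}
\begin{proof}
If $\mu_x$ is the law of $c(x)$, then $\norm{\mu_x-\mu_y}_1\leq2\mathbb{P}(c(x)\neq c(y))$. This gives the second inequality.

For the first, take independent standard exponential variables $\xi_a$, $a\in M$. Let $c(x)$ be the point of the support of $\mu_x$ that minimises $\xi_a/\mu_x(a)$. Since $\sum_a\mu_x(a)=1$, it exists and is unique almost surely. On the exceptional event let $c(x)$ be a fixed point of the support. If $\mu_x(a)$ and $\mu_y(a)$ are positive, then conditioning on $\xi_a$ gives
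\begin{align*}
\mathbb{P}\big(c(x)=c(y)=a\big)&=\Big(\sum_b\max\Big\{\frac{\mu_x(b)}{\mu_x(a)},\frac{\mu_y(b)}{\mu_y(a)}\Big\}\Big)^{-1}\\
&\geq\frac{\min\{\mu_x(a),\mu_y(a)\}}{\sum_b\max\{\mu_x(b),\mu_y(b)\}}.
\end{align*}
Put $\tau=\frac12\norm{\mu_x-\mu_y}_1$. Summing over $a$, we get $\mathbb{P}(c(x)=c(y))\geq\frac{1-\tau}{1+\tau}\geq1-2\tau$.
\end{proof}

The second lemma plays the part that Minty's theorem has in \cite{Ciosmak}.

\begin{lemma}\label{lem:minimax}
For every finite metric space $h(S)\leq\beta(S)\leq2h(S)$.
\end{lemma}
\begin{proof}
Fix $\Delta>0$. Write $w(\partial T)$ for the left-hand side of (\ref{eqn:iso}), and call $T$ admissible if it lies in a ball of radius $\Delta$.

Let $(\mu_x)$ satisfy (\ref{eqn:bar}). The sets $T_{a,s}=\{x\mid\mu_x(a)>s\}$, $s>0$, are admissible. We have
\begin{equation*}
\sum_a\int_0^\infty t(T_{a,s})\,ds=1
\end{equation*}
and
\begin{equation*}
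\sum_a\int_0^\infty w(\partial T_{a,s})\,ds=\sum_{\{x,y\}}w_{xy}\norm{\mu_x-\mu_y}_1\leq\frac\Lambda\Delta\sum_{\{x,y\}}w_{xy}d(x,y).
\end{equation*}
So one of these sets has $t(T_{a,s})>0$ and satisfies (\ref{eqn:iso}).

Now let $\Lambda>h(S)$. We look for numbers $\alpha_T\geq0$, indexed by the admissible sets, such that for all $x,y$
\begin{equation*}
\sum_T\alpha_T\mathbf{1}_T(x)\geq1\text{ and }\sum_T\alpha_T\abs{\mathbf{1}_T(x)-\mathbf{1}_T(y)}\leq\frac\Lambda\Delta d(x,y).
\end{equation*}
Suppose that there are none. By the minimax theorem, in the form of Farkas' lemma, there are $t\geq0$ and $w\geq0$ with $t(T)\leq w(\partial T)$ for all admissible $T$, and with $t(S)>\frac\Lambda\Delta\sum w_{xy}d(x,y)$. After scaling, $t(S)=1$. The set provided by (\ref{eqn:iso}) then has $w(\partial T)<t(T)$, a contradiction.

Choose $a_T$ with $T\subset B(a_T,\Delta)$ and put $\omega_x=\sum_T\alpha_T\mathbf{1}_T(x)\delta_{a_T}$. Then $\norm{\omega_x}_1\geq1$ and $\norm{\omega_x-\omega_y}_1\leq\Lambda d(x,y)/\Delta$. By (\ref{eqn:normalise}), the vectors $\omega_x/\norm{\omega_x}_1$ satisfy (\ref{eqn:bar}) with the constant $2\Lambda$.
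\end{proof}

\section{Existence of extensions}\label{s:existence}

The argument of this section is that of Lee and Naor \cite{LN}. We include it because, when written in barycentric coordinates, it needs no assumptions on $M$.

\begin{proof}[Proof that $\econv(M)\leq120\,\beta(M)$]
Let $\Lambda>\beta(M)$ and let $u\colon A\to K$ be $1$-Lipschitz. We may assume that $A$ is non-empty and closed. Put $\rho(x)=d(x,A)$. For $z\in M$ choose $\pi(z)\in A$ with $d(z,\pi(z))\leq2\rho(z)$.

For $k\in\mathbb{Z}$ let $(\mu^k_x)$ be barycentric coordinates at scale $2^k$. Let $\chi_k$ be the piecewise linear function that equals one at $2^k$, vanishes outside $(2^{k-1},2^{k+1})$, and has no other break points. On $(0,\infty)$ we have $\sum_k\chi_k=1$, and $\sum_k\abs{\chi_k'(s)}\leq4/s$ almost everywhere. Define
\begin{equation*}
m_x=\sum_k\chi_k(\rho(x))\mu_x^k\text{ for }x\notin A,\qquad m_x=\delta_x\text{ for }x\in A,
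\end{equation*}
and
\begin{equation*}
\tilde u(x)=\sum_zm_x(z)u(\pi(z)).
\end{equation*}
If $m_x(z)>0$, then $d(x,z)\leq2\rho(x)$. Hence $\rho(z)\leq3\rho(x)$ and
\begin{equation}\label{eqn:eight}
d(x,\pi(z))\leq8\rho(x).
\end{equation}
So $\tilde u(x)$ is a barycentre of a bounded subset of $K$, and it belongs to $K$. Clearly $\tilde u$ extends $u$.

Let $x,y\in M$ with $\rho(y)\leq\rho(x)$. If $d(x,y)\geq\rho(x)/2$, then (\ref{eqn:eight}) gives
\begin{equation*}
\norm{\tilde u(x)-\tilde u(y)}\leq8\rho(x)+d(x,y)+8\rho(y)\leq33\,d(x,y).
\end{equation*}
Suppose that $d(x,y)<\rho(x)/2$, so that $\rho(y)>\rho(x)/2$. Since $\chi_k(\rho(y))\neq0$ implies $2^k>\rho(y)/2$, we get
\begin{align*}
\norm{m_x-m_y}_1&\leq\sum_k\abs{\chi_k(\rho(x))-\chi_k(\rho(y))}+\sum_k\chi_k(\rho(y))\norm{\mu_x^k-\mu_y^k}_1\\
&\leq(4+2\Lambda)\frac{d(x,y)}{\rho(y)}.
\end{align*}
Pick $a\in A$ with $d(x,a)\leq\frac32\rho(x)$. By (\ref{eqn:eight}), $\norm{u(\pi(z))-u(a)}\leq10\rho(x)$ for every $z$ in the support of $m_x$ or of $m_y$. The vector $m_x-m_y$ has sum zero and $\Lambda\geq1$, so
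\begin{equation*}
\norm{\tilde u(x)-\tilde u(y)}\leq10\rho(x)\norm{m_x-m_y}_1\leq120\Lambda\,d(x,y).\qedhere
\end{equation*}
\end{proof}

\section{Necessity of the condition}\label{s:necess}

\subsection{Testing on a simplex}

\begin{lemma}\label{lem:test}
Let $A$ be an $r$-net in $M$ and let $L>\ee(M,A)$. Then $M$ has barycentric coordinates at scale $\Delta=6Lr$, with the constant $\Lambda=72L^2$.
\end{lemma}
\begin{proof}
Define a reference map $v\colon A\to\ell_\infty(A)$ by
\begin{equation*}
v(a)(b)=\max\{2Lr-d(a,b),0\}.
\end{equation*}
It is bounded and $1$-Lipschitz. Let $Y$ be the space $\ell_1(A)$ with the equivalent norm
\begin{equation*}
\norm{\nu}_Y=\max\Big\{\frac r2\norm{\nu}_1,\ \Big\lVert\sum_{a\in A}\nu(a)v(a)\Big\rVert_\infty\Big\}.
\end{equation*}
As $A$ is $r$-separated, the map $a\mapsto\delta_a$ is $1$-Lipschitz from $A$ to $Y$. Let $x\mapsto\nu_x$ be an $L$-Lipschitz extension of it to $M$. Then
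\begin{equation}\label{eqn:tv}
\norm{\nu_x-\nu_y}_1\leq\frac{2L}r\,d(x,y)\text{ for all }x,y\in M.
\end{equation}

Fix $x\in M$ and choose $b\in A$ with $d(x,b)\leq r$. Then $\norm{\nu_x-\delta_b}_Y\leq Lr$. The two terms of the norm give $\norm{\nu_x}_1\leq1+2L\leq3L$ and
\begin{equation}\label{eqn:key}
\Big\lVert v(b)-\sum_{a\in A}\nu_x(a)v(a)\Big\rVert_\infty\leq Lr.
\end{equation}
The coefficients $\nu_x(a)$ need not be non-negative, nor vanish far from $x$. However, (\ref{eqn:key}) shows that their positive part $\nu_x^+$ has substantial mass near $x$. Indeed, $v(b)(b)=2Lr$, so the coordinate $b$ of (\ref{eqn:key}) gives
\begin{equation*}
\sum_{a\in A}\nu_x(a)v(a)(b)\geq Lr.
\end{equation*}
The numbers $v(a)(b)$ lie in $[0,2Lr]$, and they vanish unless $d(a,x)\leq2Lr+r\leq3Lr$. Therefore
\begin{equation}\label{eqn:mass}
\sum_{a\in A\cap B(x,3Lr)}\nu_x^+(a)\geq\frac12.
\end{equation}

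We now discard the rest of $\nu_x$. Let $\eta$ equal one on $[0,3Lr]$, vanish on $[6Lr,\infty)$, and be affine in between. Put
\begin{equation*}
\omega_x(a)=\eta(d(x,a))\,\nu_x^+(a).
\end{equation*}
Then $\omega_x$ is non-negative and supported in $B(x,6Lr)$, and $\norm{\omega_x}_1\geq\frac12$ by (\ref{eqn:mass}). Taking positive parts does not increase $\ell_1$ distances, so (\ref{eqn:tv}) yields
\begin{equation*}
\norm{\omega_x-\omega_y}_1\leq\norm{\nu_x-\nu_y}_1+\frac{d(x,y)}{3Lr}\norm{\nu_y}_1\leq\frac{3L}r\,d(x,y).
\end{equation*}
By (\ref{eqn:normalise}), the probability vectors $\mu_x=\omega_x/\norm{\omega_x}_1$ satisfy
\begin{equation*}
\norm{\mu_x-\mu_y}_1\leq\frac{12L}r\,d(x,y)=72L^2\,\frac{d(x,y)}{\Delta}.\qedhere
\end{equation*}
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L>\enet(M)$ and $\Delta>0$. By the Kuratowski--Zorn lemma, $M$ has an $r$-net with $r=\Delta/(6L)$. Lemma \ref{lem:test} thus gives $\beta(M)\leq72\,\enet(M)^2$. The two middle inequalities in (\ref{eqn:main}) are trivial, and the last one was proved in Section \ref{s:existence}. Together with Lemma \ref{lem:round}, this proves the theorem.
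\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perm}]
The first inequality is contained in (\ref{eqn:main}). If $(\mu_x)$ and $(\mu'_{x'})$ are barycentric coordinates at scale $\Delta$ on $M$ and $M'$, then $(\mu_x\otimes\mu'_{x'})$ are such coordinates on $M\times M'$, and the constants add up. So $\beta(M\times M')\leq\beta(M)+\beta(M')$, and (\ref{eqn:main}) applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
By (\ref{eqn:main}) and Lemma \ref{lem:minimax}, it suffices to show that $\lambda(M)$ is the supremum of $\ee(S)$ over finite $S\subset M$. This is known, see \cite{BB}, and we recall the argument.

Let $A\subset S$ be finite. A linear extension operator has the form $Tf(x)=\sum_{a\in A}\nu_x(a)f(a)$. The same formula extends maps into any Banach space with the same loss, as one sees by applying functionals. Conversely, fix $a_0\in A$ and extend the evaluation map from $A$ into the dual of the space of Lipschitz functions vanishing at $a_0$. If $\tilde u$ is the extension, then $Tf(x)=f(a_0)+\langle\tilde u(x),f-f(a_0)\rangle$ is a linear extension operator. Hence $\lambda(S)=\ee(S)$.

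By restriction, $\lambda(S)\leq\lambda(M)$. For the reverse bound, let $a_0\in A\subset M$. For each finite $S\ni a_0$ take an extension operator $T_S$ from $A\cap S$ to $S$, with loss at most $L$. For fixed $f$ and $x$ the numbers $T_Sf(x)$ are bounded. Their limit along an ultrafilter refining the order of inclusion defines an extension operator from $A$ to $M$, with loss at most $L$.
\end{proof}

\begin{example}\label{exa:cube}
Let $M=\{0,1\}^n$ with the Hamming metric. We show that $\beta(M)\geq n/4$ and $\econv(M)\leq4\sqrt n$. So the first inequality in (\ref{eqn:main}) is sharp up to a constant, even with $\econv$ in place of $\enet$.

In (\ref{eqn:iso}) take $\Delta=n/4$, the uniform vector $t$, and unit weights on the edges. A point of $B(a,n/4)$ has at least $n/2$ more edges leading away from $a$ than towards $a$. Summing over $T\subset B(a,n/4)$, the internal edges cancel, so at least $n\abs{T}/2$ edges leave $T$. The right-hand side of (\ref{eqn:iso}) equals $2\Lambda\abs{T}$. Hence $\beta(M)\geq h(M)\geq n/4$.

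Now let $u$ be $1$-Lipschitz on $A\subset M$ and let $a_0\in A$. Let $\pi$ be a nearest point map onto $A$. Put $\theta(x)=\max\{1-d(x,A)/\sqrt n,0\}$ and
\begin{equation*}
\tilde u(x)=u(a_0)+\theta(x)\big(u(\pi(x))-u(a_0)\big).
\end{equation*}
Let $x\neq y$ with $\theta(y)\leq\theta(x)$. If $\theta(y)>0$, then both points are within $\sqrt n$ of $A$. So in all cases
\begin{equation*}
\norm{\tilde u(x)-\tilde u(y)}\leq n\big(\theta(x)-\theta(y)\big)+\theta(y)\big(d(x,y)+2\sqrt n\big)\leq4\sqrt n\,d(x,y).
\end{equation*}
\end{example}

\section{Extensions from nets in normed spaces}\label{s:normed}

Let $B$ be the unit ball of a finite-dimensional normed space $X$. Lower bounds on the separation modulus of normed spaces are known, see \cite{CCGGP,Naor}. The following lemma gives directly the ones that we need.

\begin{lemma}\label{lem:div}
Let $\xi_1,\dotsc,\xi_m\in X$ be unit vectors and let $f_j\in X^*$ satisfy $f_j(\xi_j)=1$. Let $t$ be a probability vector, $p\geq1$ and $\theta>0$. Suppose that
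\begin{equation*}
\sum_{j=1}^mt_j\abs{f_j(x)}^p\leq\theta^p\text{ for all }x\in B.
\end{equation*}
Then $\beta(X)\geq1/(4\theta)$.
\end{lemma}
\begin{proof}
Let $(\mu_x)$ be barycentric coordinates at scale one, with constant $\Lambda$, and put $\phi_a(x)=\mu_x(a)$. Each $\phi_a$ is Lipschitz and supported in $a+B$. Since $X$ is separable, only countably many of these functions are non-zero. By Rademacher's theorem and Fatou's lemma, $\sum_a\abs{\partial_{\xi_j}\phi_a}\leq\Lambda$ almost everywhere.

Let $\psi$ be the truncation of the identity of $\mathbb{R}$ at $\pm2\theta$. For $x\in a+B$, Markov's inequality shows that the indices with $\abs{f_j(x-a)}\geq2\theta$ have total weight at most $\frac12$. Hence
\begin{equation*}
\sum_jt_j\,\partial_{\xi_j}\big[\psi(f_j(x-a))\big]\geq\frac12\text{ almost everywhere on }a+B.
\end{equation*}
Multiplying by $\phi_a$ and integrating by parts, we get
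\begin{equation*}
\frac12\int\phi_a\leq2\theta\sum_jt_j\int\abs{\partial_{\xi_j}\phi_a}.
\end{equation*}
Summing over $a\in RB$ gives $\frac12\mathrm{vol}((R-1)B)\leq2\theta\Lambda\,\mathrm{vol}((R+1)B)$. Now let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normed}]
The dilates of $A$ are nets at all scales, with the same modulus $\ee(X,A)$. So Lemma \ref{lem:test} gives $\beta(X)\leq72\,\ee(X,A)^2$.

Let $\abs{\cdot}$ be the Euclidean norm of the ellipsoid of least volume containing $B$. John's theorem \cite{John} provides vectors $\xi_j$ with $\norm{\xi_j}=\abs{\xi_j}=1$, and a probability vector $t$, such that $\sum_jt_j\langle x,\xi_j\rangle^2=\abs{x}^2/n$ for all $x$. Thus Lemma \ref{lem:div} applies with $p=2$ and $\theta=n^{-1/2}$. In $\ell_p^n$ it applies to the coordinate vectors, with $\theta=n^{-1/p}$. Since $4\cdot72<17^2$, all the lower bounds follow.

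For the upper bound we use the smoothing argument of Bourgain \cite{Bourgain}. We may assume that $A$ is a $1$-net. Let $\Lambda>\beta(X)$ and let $(\mu_x)$ be barycentric coordinates at scale $\Delta=\sqrt\Lambda\geq1$. Translate $\mu_x$ by $-x$ and average over $x\in RB$. Let $\gamma$ be a weak* limit point of these averages as $R\to\infty$. It is a probability measure on $\Delta B$.

For a continuous, compactly supported $\varphi$ with $\abs{\varphi}\leq1$, and for $y\in X$, we have
\begin{equation*}
\Big\lvert\sum_a\mu_{x+y}(a)\varphi(a-x)-\sum_a\mu_x(a)\varphi(a-x)\Big\rvert\leq\Delta\norm{y}.
\end{equation*}
Averaging over $x$ and passing to the limit, we see that $\gamma$ and its translate by $y$ differ by at most $\Delta\norm{y}$ in the total variation norm.

Let $u$ be $1$-Lipschitz on $A$, and let $g$ be its composition with a Borel nearest point map onto $A$. Then $\norm{g(x)-g(y)}\leq\norm{x-y}+2$. Put
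\begin{equation*}
G(x)=\int g(x+z)\,d\gamma(z).
\end{equation*}
For a unit vector $\xi$ let $g_\xi(x)=\int_0^1g(x+s\xi)\,ds$. Then $\norm{g-g_\xi}\leq3$, and $g_\xi$ is $3$-Lipschitz in the direction $\xi$. Writing $g=g_\xi+(g-g_\xi)$, we obtain
\begin{equation*}
\norm{G(x+s\xi)-G(x)}\leq3s+3\Delta s\leq6\Delta s\text{ for }s>0.
\end{equation*}
Also $\norm{G(a)-u(a)}\leq\Delta+1\leq2\Delta$ for $a\in A$. Define
\begin{equation*}
\tilde u(x)=G(x)+\sum_{a\in A}\max\{1-2\norm{x-a},0\}\big(u(a)-G(a)\big).
\end{equation*}
The summands are $4\Delta$-Lipschitz, and at most one of them is non-zero at any point. So $\tilde u$ is a $14\Delta$-Lipschitz extension of $u$.
\end{proof}

\section{Subspaces of $\ell_1$}\label{s:cotype}

The subspaces in Theorem \ref{thm:cotype} are cycle spaces of graphs; projections onto such spaces are studied in \cite{DKO}. As before, we compare the given map with a reference map. We then linearise by averaging over large translations, a device that goes back to Lindenstrauss \cite{Lin}.

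\begin{proof}[Proof of Theorem \ref{thm:cotype}]
Let $g=\lfloor\log_2n\rfloor-1\geq3$. By a theorem of Erd\H{o}s and Sachs \cite{ES}, there is a $3$-regular graph $(V,E)$ of girth at least $g$ and diameter at most $g$. Orient its edges. Let $\partial\colon\ell_1(E)\to\ell_1(V)$ send an edge $\epsilon=(x,y)$ to $\delta_y-\delta_x$, and let $Z=\ker\partial$. Since $\abs{V}\leq3\cdot2^g-2$, we have
\begin{equation*}
\frac{\abs{E}}3\leq\dim Z=\frac{\abs{V}}2+1\leq n.
\end{equation*}
We shall show that $N_2(Z)\geq\sqrt g/9$. This suffices. Indeed, $g\geq\frac12\log_2n$, and $Z$ is the range of a contractive projection on $Y=Z\oplus_1\ell_1^{n-\dim Z}$, so $N_2(Y)\geq N_2(Z)$.

Every $z\in Z$ is a non-negative combination of simple cycles whose orientations agree with the signs of $z$. Each of these cycles has at least $g$ edges. Hence
\begin{equation}\label{eqn:girth}
\norm{z}_1\geq g\abs{z(\epsilon)}\text{ for all }z\in Z,\ \epsilon\in E.
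\end{equation}
Fix a root in $V$. Let $p_x\in\ell_1(E)$ be the signed indicator of a shortest path from the root to $x$. For $\epsilon=(x,y)\in E$ put $c_\epsilon=p_x+\delta_\epsilon-p_y\in Z$. The linear map sending $\delta_\epsilon$ to $c_\epsilon$ is $\phi\mapsto\phi-\sum_x(\partial\phi)(x)p_x$, a projection onto $Z$. Taking its trace, we get
\begin{equation}\label{eqn:trace}
\sum_{\epsilon\in E}c_\epsilon(\epsilon)=\dim Z\geq\frac{\abs{E}}3.
\end{equation}

Choose a basis of the lattice generated by the vectors $c_\epsilon$. Let $Q$ be the set of lattice points with all coordinates in $\{1,\dotsc,m\}$, and let $Q_\epsilon=\{q\in Q\mid q+c_\epsilon\in Q\}$. Then $\abs{Q_\epsilon}/\abs{Q}\to1$ as $m\to\infty$.

We define a Markov chain on $S=V\times Q$. For $\epsilon=(x,y)\in E$ and $q\in Q_\epsilon$, it moves between $(x,q)$ and $(y,q+c_\epsilon)$ with probability $\frac13$ in each direction. With the remaining probability it stays put. The transition matrix is symmetric, so the chain is reversible for the uniform distribution.

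Put $u(x,q)=q\in Z$, and consider the reference map $v(x,q)=q+p_x\in\ell_1(E)$. Each move changes $v$ by a vector of norm one, and $\norm{u-v}_1\leq g$. Therefore $\norm{u(W_s)-u(W_0)}_1\leq3g$ for $s\leq g$.

Let $N>N_2(Z)$ and let $\tilde u\colon S\to Z$ satisfy (\ref{eqn:cotype}) with $t=g$. With $\zeta=\tilde u-u$, we get
\begin{equation}\label{eqn:two}
\mathbb{E}\norm{\zeta(W_0)}_1^2\leq9g^2N^2\text{ and }\mathbb{E}\norm{\tilde u(W_1)-\tilde u(W_0)}_1\leq3\sqrt g\,N.
\end{equation}
For $x\in V$ and $\epsilon=(x,y)\in E$ define the following elements of $Z$:
\begin{equation*}
\bar\zeta_x=\frac1{\abs{Q}}\sum_{q\in Q}\zeta(x,q),\qquad z_\epsilon=\frac1{\abs{Q}}\sum_{q\in Q_\epsilon}\big(\tilde u(y,q+c_\epsilon)-\tilde u(x,q)\big).
\end{equation*}
By the first bound in (\ref{eqn:two}) and the Cauchy--Schwarz inequality, a subset $Q'\subset Q$ contributes at most $3gN(\abs{V}\abs{Q'}/\abs{Q})^{1/2}$ to $\bar\zeta_x$ in norm. Consequently
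\begin{equation*}
z_\epsilon=c_\epsilon+\bar\zeta_y-\bar\zeta_x+o(1)\text{ as }m\to\infty.
\end{equation*}
This is where the constraint is used. Since $\bar\zeta_x\in Z$ for every $x$,
\begin{equation*}
\sum_{\epsilon=(x,y)\in E}(\bar\zeta_y-\bar\zeta_x)(\epsilon)=\sum_{x\in V}(\partial\bar\zeta_x)(x)=0.
\end{equation*}
So (\ref{eqn:trace}) gives $\sum_\epsilon z_\epsilon(\epsilon)\geq\abs{E}/3-o(1)$. By (\ref{eqn:girth}), the equality $\abs{E}=\frac32\abs{V}$ and the second bound in (\ref{eqn:two}),
\begin{equation*}
\frac g3-o(1)\leq\frac1{\abs{E}}\sum_{\epsilon\in E}\norm{z_\epsilon}_1\leq\mathbb{E}\norm{\tilde u(W_1)-\tilde u(W_0)}_1\leq3\sqrt g\,N.
\end{equation*}
Letting $m\to\infty$, we obtain $N\geq\sqrt g/9$.
\end{proof}

\section{Further generalisations}\label{s:further}

The linear structure of the target is not essential in Section \ref{s:existence}. Let $u$ take values in a complete metric space. Applying the estimates of that section to the compositions of $u$ with $1$-Lipschitz real functions, we see that the image of $m_x$ under $u\circ\pi$ is a $120\Lambda$-Lipschitz function of $x$ in the Wasserstein metric $W_1$. A complete $\mathrm{CAT}(0)$ space has a barycentre map that is $1$-Lipschitz in this metric, see \cite{Sturm}. So, by Theorem \ref{thm:main}, Lipschitz maps from subsets of $M$ into any such space extend with a loss of at most $C\,\ee(M)^2$.

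Theorem \ref{thm:main} decides when $\ee(M)$ is finite, but it determines the value only up to a square. In particular, we do not determine the order of $\ee(\ell_2^n)$, which lies between $n^{1/4}$ and $n^{1/2}$. Since $\beta(\ell_2^n)$ is of order $\sqrt n$, see \cite{CCGGP,Naor}, Theorem \ref{thm:normed} shows that a better lower bound would require sets other than nets. We also do not know whether the square is needed in Corollary \ref{cor:perm}.

\end{document}
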